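\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,geometry,hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\N}{N}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Xb}{\overline{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
We show that the Chow group of zero-cycles of a smooth projective variety over a finite field need not inject into the Grothendieck group. In characteristic $p$ and dimension $d$, we prove that the kernel is killed by the prime-to-$p$ part of $\lcm(1,\dots,d-1)$, which improves on the classical bound $(d-1)!$, and that every prime allowed by this bound does occur. As a consequence, we find the smallest dimension in which the Chow groups of such a variety can differ from the graded groups of the topological filtration: it is three in odd characteristic, and four in characteristic two.
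\end{abstract}
\title{Zero-cycles and $K$-theory over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This text compares two equivalence relations on the zero-cycles of a variety over a finite field: rational equivalence, and equality of classes in the Grothendieck group. By the class field theory of Kato and Saito \cite{KS}, the first is governed by the abelian \'etale covers of the variety. We thus ask whether the class of a zero-cycle in $K$-theory determines its Frobenius element.\\

Let $X$ be a smooth projective variety of dimension $d$ over a field, and let $\N(X)$ be the kernel of the natural map
\[
\varphi \colon \CH_0(X) \to K_0(X).
\]
By the Riemann--Roch theorem without denominators, this group is killed by $(d-1)!$, so that it vanishes for curves and surfaces. It vanishes in every dimension when the field is algebraically closed, as a consequence of Roitman's theorem \cite{Lev}. For cycles of positive dimension, the analogous map has long been known to have a kernel \cite[Expos\'e~XIV, \S4]{SGA6}. Zero-cycles can also die over other fields, as does a real point of the affine three-sphere \cite{Swan}. Finite fields are the other classical case where the torsion of $\CH_0(X)$ is understood. To our knowledge it was not known whether $\varphi$ is injective over these fields, even for threefolds.\\

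The main purpose of this paper is to show that it is not, and to determine the primes at which injectivity fails. Over a finite field of characteristic $p$, we prove (Corollary~\ref{cor:primes}) that $\N(X)$ has an element of prime order $\ell$ for some $X$ of dimension $d$ if and only if
\[
\ell \neq p \quad \text{ and } \quad \ell < d.
\]
In particular, over any finite field of odd characteristic, we obtain a geometrically connected threefold carrying a non-zero class in $\CH_0$ which vanishes in $K_0$.

We also bound the exponent of $\N(X)$: it divides the prime-to-$p$ part of
\[
\lcm(1,2,\dots,d-1)
\]
(Theorem~\ref{th:bound}). The contribution of a given prime is therefore less than $d$, whereas its contribution to $(d-1)!$ grows exponentially with $d$. Our bound is attained for $d\leq 4$. We do not determine the optimal exponent in all dimensions. We do show that every integer prime to $p$ occurs as an order, and that for infinitely many $d$ the contribution of a given prime is correct up to a factor logarithmic in $d$.\\

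To obtain the bound, we observe that a relation in $K_0(X)$ trivializes a determinant of cohomology. It follows that a character of the fundamental group vanishes on $\N(X)$ as soon as it lifts to a Galois invariant class in a Tate twist of the torsion of the geometric Grothendieck group. A truncated logarithm provides such a lifting, up to its denominators. At the prime $p$ we use instead the action of the Frobenius morphism on Quillen's spectral sequence. The examples are towers of curve bundles, built so as to carry a torsion line bundle whose top self-intersection has maximal order. The resulting zero-cycle is detected by a Weil pairing on the curve at the bottom of the tower.\\

Some of the ingredients are borrowed. Comparing the weights of an Adams operation at generic points of different dimensions is a classical way to control the topological filtration, see \cite{Sou,Mer,Hau-dual}, and \cite{Hau-deg} for the use of Frobenius in this role. The effect of the relation $[L]^n=1$ on the filtration goes back to Atiyah \cite{Ati}. Free quotients of products of curves were used by Benoist and Ottem \cite{BO} to obtain non-zero products of torsion cohomology classes in small dimension.

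\section{Basic facts}
\subsection{Varieties} The base field is denoted by $k$. A \emph{variety} is a connected smooth projective $k$-scheme; we say explicitly when it is geometrically connected. A \emph{curve} is a variety of dimension one. When $k$ is finite, we let $q$ be its cardinality, $p$ its characteristic, $k_r$ its extension of degree $r$, and $G$ the Galois group of an algebraic closure $\kb$. We then write $\Xb$ for $X_{\kb}$.

\subsection{Notations} If $M$ is an abelian group, then $M[n]$ and $M/n$ are the kernel and the cokernel of multiplication by $n$. For a prime $\ell$, we write $M\{\ell\}$ for the $\ell$-primary torsion subgroup. If $k$ is finite, $\ell \neq p$, and $M$ is an $\ell$-primary torsion $G$-module, then $M(-1)=\operatorname{Hom}_{\Z_\ell}(\Z_\ell(1),M)$ is its Tate twist.

\subsection{The topological filtration}\label{sect:top} \cite[Examples~15.1.5 and 15.3.6]{Ful} Let $X$ be a variety of dimension $d$. Filter $K_0(X)$ by the dimension of the support. Mapping an integral closed subscheme to its structure sheaf gives surjections
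\[
\varphi \colon \CH_i(X) \to \gr_i K_0(X).
\]
The kernel is zero for $i=d$, and is killed by $(d-i-1)!$ for $i<d$. We denote by $\N(X)$ the kernel for $i=0$. Being torsion, its elements have degree zero.

If $L$ is a line bundle, multiplication by $[L]-1$ lowers the filtration by one, and corresponds under $\varphi$ to multiplication by $c_1(L)$.

\subsection{Quillen's spectral sequence}\label{sect:QSS} \cite[\S7, Theorem~5.4 and Proposition~5.14]{Qui} The filtration of the category of coherent sheaves by the dimension of the support yields a spectral sequence
\[
E^1_{i,j}=\coprod_{x\in X_{(i)}} K_{i+j}(\kappa(x)) \Rightarrow K_{i+j}(X),
\]
where $X_{(i)}$ is the set of points of dimension $i$. We have $E^2_{0,0}=\CH_0(X)$ and $E^\infty_{0,0}=\gr_0K_0(X)$. Hence $\N(X)$ has a filtration whose quotients are the images of the differentials
\[
\partial^r \colon E^r_{r,1-r} \to E^r_{0,0} \qquad (2\leq r\leq d).
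\]

\subsection{Class field theory}\label{sect:CFT} \cite[Theorem~1]{KS}, \cite{CSS} Let $X$ be a variety over a finite field. Mapping a closed point to its Frobenius element defines an injective homomorphism $\CH_0(X) \to \pi_1^{ab}(X)$. For $\chi \in H^1(X,\Q_\ell/\Z_\ell)$ and $z \in \CH_0(X)$, we write $\chi(z)$ for the value of the character $\chi$ on the image of $z$. Thus an element $z$ of $\CH_0(X)\{\ell\}$ is zero if $\chi(z)=0$ for all such $\chi$.

\subsection{Torsion line bundles}\label{sect:pairing} Let $n$ be an integer invertible in $k$, and $V$ a regular projective $k$-scheme. An element $\alpha \in H^1(V,\mu_n)$ is the class of a line bundle together with a trivialization of its $n$-th power. Its restriction to a closed point $v$ lies in $\kappa(v)^\times/n$. Taking the norm to $k$ and extending linearly, we obtain an element $\alpha(z) \in k^\times/n$ for every zero-cycle $z$. For any morphism $f$ of such schemes, we have
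\begin{equation}\label{eq:push}
(f^*\alpha)(z)=\alpha(f_*z).
\end{equation}
Let now $f$ be a finite surjective morphism between regular connected projective $k$-schemes of dimension one. Taking the norm of the line bundle and of its trivialization defines a class $f_*\alpha$, and
\begin{equation}\label{eq:pull}
(f_*\alpha)(z)=\alpha(f^*z).
\end{equation}
Indeed, once the line bundle is trivialized along a fibre of $f$, this is the usual formula for the value of the norm of a unit.

Every class on $\PP^1$ comes from $k$. It therefore follows from \eqref{eq:push} and \eqref{eq:pull} that $\alpha(z)$ depends only on the rational equivalence class of $z$.

Let $B$ be a geometrically connected curve, and $b'\in \Pic(B)$ a class of degree zero. Then $\alpha(b')$ depends only on the image $b$ of $\alpha$ in $\Pic(B)[n]$. We denote it by
\[
\langle b,b'\rangle \in k^\times/n.
\]
This is the Tate--Lichtenbaum pairing.

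\subsection{The Weil pairing}\label{sect:Weil} \cite{Howe} Let $E$ be an elliptic curve, and $m$ an integer invertible in $k$. We identify $E(k)$ with $\Pic^0(E)$. Let $D,D'$ be divisors with disjoint supports such that $mD=\dv(f)$ and $mD'=\dv(f')$. Then the Weil pairing of their classes is $e_m(D,D')=f(D')/f'(D)$, up to an inversion which depends on conventions.

\section{The action of Frobenius}
We first deal with the torsion at the characteristic.

\begin{proposition}\label{prop:frob}
Let $X$ be a variety of dimension $d$ over a perfect field of characteristic $p>0$. Then $\N(X)$ is killed by $(p-1)(p^2-1)\cdots(p^{d-1}-1)$. In particular it has no $p$-torsion.
\end{proposition}
\begin{proof}
The absolute Frobenius morphism $F\colon X\to X$ is finite, and is the identity on the underlying space. The functor $F_*$ is thus exact on coherent sheaves and preserves supports, so it acts on the spectral sequence of \ref{sect:QSS}. On the summand $K_m(\kappa(x))$ of the first page, it acts by the transfer along the Frobenius endomorphism of $\kappa(x)$.

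For $x\in X_{(i)}$, this endomorphism is a purely inseparable extension of degree $p^i$. When $i=0$ the transfer is the identity of $K_0(\kappa(x))$. When $i\geq 1$, the norm of $u\in\kappa(x)^\times$ to the subfield $\kappa(x)^p$ is $u^{p^i}$, so that the transfer on $K_1(\kappa(x))$ is $u\mapsto u^{p^{i-1}}$.

Hence $F_*$ acts by $1$ on $E^r_{0,0}$, and by $p^{r-1}$ on $E^r_{r,1-r}$. Since it commutes with $\partial^r$, we obtain $(p^{r-1}-1)\cdot\partial^r=0$. We conclude using \ref{sect:QSS}.
\end{proof}

\section{Determinants and logarithms}
In this section $k$ is finite and $\ell$ is a prime different from $p$. Until Theorem~\ref{th:bound}, we fix a geometrically connected variety $X$ of dimension $d\geq 2$.\\

Let $z$ be a zero-cycle of degree zero on $X$, and write $\sum m_a\cdot a$ for its pull-back to $\Xb$. To a line bundle $L$ on $\Xb$ we attach the $\kb$-line
\[
L(z)=\bigotimes_a L_a^{\otimes m_a}.
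\]
The automorphisms of $L$ are scalars, and act trivially on $L(z)$ because $\sum m_a=0$. The isomorphism classes of pairs $(L,s)$, with $s$ a non-zero element of $L(z)$, form a group $P_z$. We have an exact sequence of $G$-modules
\begin{equation}\label{eq:ext}
0\to \kb^\times \to P_z \to \Pic(\Xb)\to 0.
\end{equation}

We denote by $\widetilde{K}_0(\Xb)$ the group of classes of rank zero.

\begin{lemma}\label{lemm:det}
Assume that $\varphi(z)=0$. Then $\det\colon \widetilde{K}_0(\Xb)\to\Pic(\Xb)$ lifts to a $G$-equivariant homomorphism $\widetilde{K}_0(\Xb)\to P_z$.
\end{lemma}
\begin{proof}
Write $z=z^+-z^-$ with $z^\pm$ effective. Let $\Fc^\pm$ be the direct sum of the structure sheaves of the points of $z^\pm$, repeated according to their multiplicities. Then $[\Fc^+]=[\Fc^-]$ in the Grothendieck group of coherent sheaves on $X$. By Heller's criterion \cite{Hel}, this means that there are coherent sheaves $\mathcal{A},\mathcal{B},\mathcal{C}$ on $X$ and two exact sequences
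\begin{equation}\label{eq:heller}
0\to \mathcal{A}\to \Fc^\pm\oplus\mathcal{C}\to\mathcal{B}\to 0.
\end{equation}

For a vector bundle $V$ on $\Xb$ and a coherent sheaf $\mathcal{G}$ on $X$, consider the graded line
\[
\delta(V,\mathcal{G})=\det R\Gamma(\Xb,V\otimes\mathcal{G})
\]
of Knudsen and Mumford \cite[Chapter~I]{KM}. The sequences \eqref{eq:heller} identify both lines $\delta(V,\Fc^\pm)\otimes\delta(V,\mathcal{C})$ with $\delta(V,\mathcal{A})\otimes\delta(V,\mathcal{B})$. This gives an isomorphism
\[
s_V\colon\delta(V,\Fc^-)\to\delta(V,\Fc^+),
\]
which is functorial for isomorphisms of vector bundles. It is compatible with Galois conjugation, since the sequences \eqref{eq:heller} are defined over $k$.

An exact sequence $0\to V'\to V\to V''\to0$ yields isomorphisms
\[
\delta(V,\mathcal{G})\simeq\delta(V',\mathcal{G})\otimes\delta(V'',\mathcal{G}).
\]
With the sign rule for graded lines, these are compatible with exact sequences in $\mathcal{G}$; this is the compatibility of the determinant with $3\times3$ diagrams (\emph{loc.\ cit.}, see also \cite[\S4]{Del}). Therefore they carry $s_V$ to $s_{V'}\otimes s_{V''}$.

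Assume now that $V$ has even rank. The space $\Gamma(\Xb,V\otimes\Fc^\pm)$ is a direct sum of fibres of $V$, all of even dimension. Hence the identification $\delta(V,\Fc^\pm)\simeq(\det V)(z^\pm)$ does not depend on an ordering of the summands. It is thus compatible with Galois conjugation, and with exact sequences of bundles of even rank. Viewing $s_V$ as an element of $(\det V)(z)$, we obtain an additive and equivariant assignment
\[
V\mapsto(\det V,s_V)\in P_z
\]
on the bundles of even rank. These form a cofinal subcategory, closed under extensions, of the category of all vector bundles. By the cofinality lemma \cite[II.7.2]{Wei}, its Grothendieck group is the subgroup of classes of even rank in $K_0(\Xb)$, which contains $\widetilde{K}_0(\Xb)$.
\end{proof}

By Kummer theory we have $H^1(\Xb,\Q_\ell/\Z_\ell)=\Pic(\Xb)\{\ell\}(-1)$. For $\chi\in H^1(X,\Q_\ell/\Z_\ell)$, we write $\overline\chi$ for its image in this group, which is $G$-invariant.

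\begin{lemma}\label{lemm:char}
If $\overline\chi$ is the image of a $G$-invariant element of $P_z\{\ell\}(-1)$, then $\chi(z)=0$.
\end{lemma}
\begin{proof}
Let $n$ be a power of $\ell$, and $A=\mu_n$ or $\Z/n$. For an $A$-torsor $T$ on $\Xb$, let $T(z)$ be the sum of the $A$-torsors $m_a\cdot T_a$. As above, the isomorphism classes of pairs $(T,s)$ with $s\in T(z)$ form a $G$-module $P_z(A)$, which is an extension of $H^1(\Xb,A)$ by $A$. Comparing with the $n$-torsion of \eqref{eq:ext}, we see that the inclusion $\mu_n\subset\mathbb{G}_m$ induces an isomorphism $P_z(\mu_n)\simeq P_z[n]$. Twisting, we get
\[
P_z(\Z/n)\simeq P_z[n](-1).
\]

Take $n$ so large that $\chi$ comes from a $\Z/n$-torsor $T$ on $X$, and that the given invariant element is killed by $n$. This element is then of the form $(T_{\kb},s)$. The torsor $T_{\kb}(z)$ is defined over $k$: it is the sum of the corestrictions to $k$ of the fibres of $T$ at the closed points of $z$, counted with multiplicities. The Frobenius element of $G$ thus acts on it by translation by $\pm\chi(z)$, and the pairs $(T_{\kb},s)$ and $(T_{\kb},s\pm\chi(z))$ are isomorphic. As the automorphisms of $T_{\kb}$ act trivially on $T_{\kb}(z)$, we have $\chi(z)=0$.
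\end{proof}

It remains to lift invariant classes along the determinant. We set
\[
c=\lcm(1,\dots,d-1).
\]

\begin{lemma}\label{lemm:log}
The cokernel of the following map is killed by $c$:
\[
\det\colon\big(K_0(\Xb)\{\ell\}(-1)\big)^G\to\big(\Pic(\Xb)\{\ell\}(-1)\big)^G.
\]
\end{lemma}
\begin{proof}
Let $M=K_0(\Xb)\{\ell\}$, and let $M_0\subset M$ be the $\ell$-primary torsion of $\gr_0K_0(\Xb)$. Since $d\geq2$, the determinant vanishes on $M_0$. Consider the polynomial
\[
\lambda(u)=\sum_{i=1}^{d-1}(-1)^{i-1}\,\frac{c}{i}\,(u-1)^i\ \in\Z[u].
\]
It is the truncation of $c\cdot\log u$. Hence $\lambda(uv)-\lambda(u)-\lambda(v)$ is a polynomial in $u-1$ and $v-1$, with integer coefficients and without terms of total degree $<d$. By \ref{sect:top}, the map $L\mapsto\lambda[L]$ is therefore additive modulo $\gr_0K_0(\Xb)$.

Let $L$ be a line bundle of order $\ell^r$, and $x=[L]-1$. From $(1+x)^{\ell^r}=1$ we get $\ell^rx\in x^2\Z[x]$. As $x$ is nilpotent, it belongs to $M$, and so does $\lambda[L]$. We have thus defined an equivariant homomorphism
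\[
\lambda\colon\Pic(\Xb)\{\ell\}\to M/M_0.
\]
The determinant of $x^i$ is trivial for $i\geq2$, so that $\det\circ\lambda$ is multiplication by $c$.

If $\xi\in\Pic(\Xb)\{\ell\}(-1)$ is invariant, then so is $\lambda(\xi)\in(M/M_0)(-1)$. By Lemma~\ref{lemm:weights} below, the latter lifts to an invariant element of $M(-1)$, whose determinant is $c\cdot\xi$.
\end{proof}

\begin{lemma}\label{lemm:weights}
Let $\sigma\in G$ be the Frobenius element. Then $\sigma-1$ is surjective on $M_0(-1)$.
\end{lemma}
\begin{proof}
The kernel of $\CH_0(\Xb)\to\gr_0K_0(\Xb)$ being torsion, the $G$-module $M_0$ is a quotient of $\CH_0(\Xb)\{\ell\}$. By Roitman's theorem \cite{Blo}, the Albanese map identifies the latter with $\Alb_X(\kb)\{\ell\}$, which is a quotient of the rational Tate module $V_\ell(\Alb_X)$. By Weil's theorem the eigenvalues of $\sigma$ on $V_\ell(\Alb_X)(-1)$ have absolute value $q^{-1/2}$. Thus $\sigma-1$ is bijective on this space, and surjective on its quotients.
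\end{proof}

\begin{theorem}\label{th:bound}
Let $X$ be a variety of dimension $d\geq2$ over a finite field of characteristic $p$. Then $\N(X)$ is killed by the prime-to-$p$ part of $\lcm(1,\dots,d-1)$.
\end{theorem}
\begin{proof}
Replacing $k$ by $H^0(X,\Oc_X)$, we may assume that $X$ is geometrically connected. In view of Proposition~\ref{prop:frob}, it suffices to prove that $c\cdot z=0$ for $z\in\N(X)\{\ell\}$ and $\ell\neq p$.

Let $\chi\in H^1(X,\Q_\ell/\Z_\ell)$. By Lemma~\ref{lemm:log}, the class $c\cdot\overline\chi$ is the determinant of an invariant element of $K_0(\Xb)\{\ell\}(-1)$. Torsion classes have rank zero, so by Lemma~\ref{lemm:det} the class $c\cdot\overline\chi$ lifts to an invariant element of $P_z\{\ell\}(-1)$. Lemma~\ref{lemm:char} gives $\chi(c\cdot z)=0$. We conclude with \ref{sect:CFT}.
\end{proof}

\section{Towers of curves}
In this section the field $k$ is arbitrary. We fix an integer $n\geq2$ invertible in $k$, and an integer $d\geq2$.\\

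The next lemma raises the dimension by one, and divides the order of a torsion line bundle by $n$. The order of its top self-intersection is divided by no more than $n$.

\begin{lemma}\label{lemm:step}
Let $Y$ be a geometrically connected variety of dimension $m\geq1$. Let $e=n^i$ with $i\geq2$, and $L$ a line bundle on $Y$ with $L^{\otimes e}$ trivial. Then there are a geometrically connected variety $Y'$ of dimension $m+1$, a morphism $\pi\colon Y'\to Y$ admitting a section, and a line bundle $L'$ on $Y'$ with $L'^{\otimes e/n}$ trivial, such that in $\CH_0(Y)$
\[
\pi_*\big(c_1(L')^{m+1}\big)=nu\cdot c_1(L)^m,\quad\text{ with } u\equiv1 \bmod n.
\]
\end{lemma}
\begin{proof}
Let $C$ be the smooth projective model of the plane curve
\[
y^e=t^n(t-1),
\]
which is defined over the prime field. The function $t$ makes $C$ a cover of $\PP^1$ with group $\mu_e$, acting by multiplication on $y$. This cover is totally ramified over $1$, hence $C$ is geometrically connected. It is also totally ramified over $\infty$, since $n+1$ is prime to $e$. Over $0$ the ramification index is $e/n$. Let $P_0,P_1,P_\infty$ be the reduced fibres over $0,1,\infty$. They have degrees $n,1,1$, and
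\begin{equation}\label{eq:div}
\begin{gathered}
\dv(t)=\frac{e}{n}(P_0-nP_\infty),\qquad\dv(t-1)=e(P_1-P_\infty),\\
\dv(y)=P_0+P_1-(n+1)P_\infty.
\end{gathered}
\end{equation}

A trivialization of $L^{\otimes e}$ defines a $\mu_e$-torsor $T\to Y$. We let
\[
Y'=(C\times T)/\mu_e.
\]
The projection $\pi\colon Y'\to Y$ is \'etale locally a product with fibre $C$, and $Y'$ is finite over $\PP^1\times Y$. Thus $Y'$ is a geometrically connected variety. The divisors $P_j$ are invariant. They give pairwise disjoint divisors $D_0,D_1,D_\infty$ on $Y'$, which are \'etale of degrees $n,1,1$ over $Y$. In particular $\pi$ has a section.

The function $t$ descends to $Y'$. Replacing $T$ by the opposite torsor if necessary, the function $y$ descends to a rational section of $\pi^*L$. Write $h=\pi^*c_1(L)$. From \eqref{eq:div} we obtain, in $\Pic(Y')$,
\[
\frac{e}{n}(D_0-nD_\infty)=0,\qquad eD_\infty=eD_1,\qquad h=D_0+D_1-(n+1)D_\infty.
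\]
We set $L'=\Oc(D_0-nD_\infty)$, so that $L'^{\otimes e/n}$ is trivial. The divisors being disjoint, we have in the Chow ring
\[
D_0^2=D_0\cdot h,\qquad e\cdot D_\infty^2=0,\qquad(n+1)\cdot D_\infty^2=-D_\infty\cdot h.
\]
Let $w$ be an integer such that $w(n+1)\equiv-1 \bmod e$. Then $D_\infty^2=w\cdot D_\infty\cdot h$, and
\[
c_1(L')^{m+1}=D_0^{m+1}+(-n)^{m+1}D_\infty^{m+1}=\big(D_0+(-n)^{m+1}w^mD_\infty\big)\cdot h^m.
\]
The projection formula gives the statement, with $u=1-(-nw)^m$.
\end{proof}

\begin{lemma}\label{lemm:proj}
Let $\pi\colon X\to B$ be a morphism from a variety to a geometrically connected curve. Let $\alpha\in H^1(X,\mu_n)$, with underlying line bundle $L$. For $\gamma\in\CH_1(X)$, and $b'\in\Pic(B)$ of degree zero, we have in $k^\times/n$
\[
\alpha(\gamma\cdot\pi^*b')=\big\langle\pi_*(c_1(L)\cdot\gamma),\,b'\big\rangle.
\]
\end{lemma}
\begin{proof}
We may assume that $\gamma=j_*[\Gamma]$, where $j\colon\Gamma\to X$ is the normalization of an integral closed subscheme of dimension one. Let $f=\pi\circ j$.

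If the image of $f$ is a point, then $f^*b'=0$, while $f_*c_1(j^*L)$ is a multiple of this point and has degree zero. Both sides are then trivial. Otherwise $f$ is finite and surjective. By \eqref{eq:push} and \eqref{eq:pull} we have $\alpha(j_*f^*b')=(f_*j^*\alpha)(b')$, and the line bundle underlying $f_*j^*\alpha$ has class $f_*c_1(j^*L)=\pi_*(c_1(L)\cdot\gamma)$.
\end{proof}

\begin{definition}\label{def:adm}
A geometrically connected curve $B$ is \emph{$(n,d)$-admissible} if there are $b\in\Pic(B)[n^d]$ and $b'\in\Pic(B)[n]$ such that $\langle n^{d-1}b,b'\rangle$ has order $n$ in $k^\times/n$.
\end{definition}

Such curves will be constructed in the next section.

\begin{proposition}\label{prop:tower}
Let $B$ be an $(n,d)$-admissible curve. There are a geometrically connected variety $X$ of dimension $d$, a morphism $X\to B$ admitting a section, and an element $z\in\CH_0(X)$ of order $n$, with the following properties. Let $\ell$ be a prime dividing $n$, and $\ell^a$ its largest power dividing $n$.
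\begin{enumerate}[a)]
\item\label{item:prime} If $d>\ell$, then $(n/\ell)\cdot z\in\N(X)$.
\item\label{item:power} If $d>a\ell^a$, then $(n/\ell^a)\cdot z\in\N(X)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $b,b'$ as in Definition~\ref{def:adm}. Starting from the line bundle $\Oc(b)$ on $B$, we apply Lemma~\ref{lemm:step} successively with $e=n^d,n^{d-1},\dots,n^2$. We obtain $\pi\colon X\to B$, and a line bundle $L$ on $X$ with $L^{\otimes n}$ trivial. Since $n^db=0$, and the factors $u$ are congruent to $1$ modulo $n$, we have
\[
\pi_*\big(c_1(L)^d\big)=n^{d-1}b.
\]
We define
\[
z=c_1(L)^{d-1}\cdot\pi^*b'\in\CH_0(X).
\]
This class is killed by $n$. Let $\alpha\in H^1(X,\mu_n)$ be a lifting of $L$. By Lemma~\ref{lemm:proj} we have $\alpha(z)=\langle n^{d-1}b,b'\rangle$, so that $z$ has order exactly $n$.

Consider now the elements $x=[L]-1$ and $y=\pi^*([\Oc(b')]-1)$ of $K_0(X)$. By \ref{sect:top} we have $yx^{d-1}=\varphi(z)$ and $yx^d=0$. Since $B$ is a curve we have $y^2=0$, hence $ny=(1+y)^n-1=0$. Finally $(1+x)^n=1$. It follows that $f(t)\mapsto(n/\ell^a)\cdot y\cdot f(x)$ is a well-defined additive map from the local ring
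\[
R=(\Z/\ell^a)[t]\big/\big(t^d,\ (1+t)^n-1\big)
\]
to $K_0(X)$. It sends $t^{d-1}$ to $\varphi((n/\ell^a)\cdot z)$.

The polynomial $(1+t)^n-1$ is the product of $(1+t)^{\ell^a}-1$ and of a polynomial with constant term $n/\ell^a$. The second factor is invertible in $R$, hence
\begin{equation}\label{eq:rel}
\sum_{i=1}^{\ell^a}\binom{\ell^a}{i}t^i=0\quad\text{ in }R.
\end{equation}

Assume that $d>\ell$, and multiply \eqref{eq:rel} by $t^{d-1-\ell}$. The terms with $i<\ell$ vanish because their coefficients are divisible by $\ell^a$, and those with $i>\ell$ because $t^d=0$. The coefficient $\binom{\ell^a}{\ell}$ has $\ell$-adic valuation $a-1$. Therefore $\ell^{a-1}t^{d-1}=0$, which proves \eqref{item:prime}.

By \eqref{eq:rel} we also have $t^{\ell^a}\in\ell R$. Thus $t^{a\ell^a}=0$, which proves \eqref{item:power}.
\end{proof}

\section{The base curve}
We keep the integers $n,d\geq2$. The divisibility required in Definition~\ref{def:adm} forces the pairing to be the class of a root of unity:

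\begin{lemma}\label{lemm:weil}
Let $E$ be an elliptic curve, $b\in E(k)[n^d]$ and $b'\in E(k)[n]$. Then $\langle n^{d-1}b,b'\rangle$ is the class of $e_{n^d}(b,b')^{\pm1}$ in $k^\times/n$.
\end{lemma}
\begin{proof}
Represent $b,b'$ by divisors $D,D'$ with disjoint supports, and write $n^dD=\dv(f)$ and $nD'=\dv(g)$. By \ref{sect:pairing}, the element $\langle n^{d-1}b,b'\rangle$ is the class of $f(D')^{\pm1}$. By \ref{sect:Weil},
\[
e_{n^d}(b,b')^{\pm1}=f(D')\big/g(D)^{n^{d-1}},
\]
and the denominator is an $n$-th power because $d\geq2$.
\end{proof}

\begin{example}
There are elliptic curves over $\Q$ with torsion subgroup $\Z/8\oplus\Z/2$ \cite{Kub}. If $b,b'$ generate the two summands, then $e_8(b,b')=e_2(4b,b')=-1$. Such a curve is therefore $(2,3)$-admissible, and Proposition~\ref{prop:tower} gives a threefold $X$ over $\Q$ with $\N(X)\neq0$.
\end{example}

For the rest of this section, the field $k$ is finite with $q>2$, and $n=q-1$.

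\begin{lemma}\label{lemm:elliptic}
For every large enough prime $r$, there are an elliptic curve $E$ over $k_r$ and points $b\in E(k_r)[n^d]$, $b'\in E(k_r)[n]$, such that the norm of $\langle n^{d-1}b,b'\rangle\in k_r^\times/n$ generates $k^\times$. In particular $E$ is $(n,d)$-admissible over $k_r$.
\end{lemma}
\begin{proof}
Let $m=n^d$, and consider the Tate curve $\mathbb{G}_m/s^{m\Z}$ over $k((s))$ \cite[Chapter~V]{Sil}. Let $b$ be the class of $s$, and $b'$ the class of a generator of $k^\times$. The point $b$ and a primitive $m$-th root of unity form a basis of the $m$-torsion. Hence $\zeta=e_m(b,b')$ has order $n$, and so generates $k^\times$.

The curve and the two torsion points are defined over a finitely generated $k$-subalgebra $A$ of $k((s))$. As $k$ is algebraically closed in $k((s))$, the scheme $\Spec(A)$ is geometrically integral. By the Lang--Weil estimates \cite{LW}, it has a $k_r$-point for every large $r$. Specializing at this point, we obtain $E,b,b'$ over $k_r$ with $e_m(b,b')=\zeta$. By Lemma~\ref{lemm:weil} the norm of $\langle n^{d-1}b,b'\rangle$ is $\zeta^{\pm r}$, which is a generator when $r$ is prime to $n$.
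\end{proof}

\begin{proposition}\label{prop:base}
There is an $(n,d)$-admissible curve over $k$.
\end{proposition}
\begin{proof}
Fix an integer $\epsilon\geq2$ prime to $pn$. Let $r$ be a large prime, and take $E,b,b'$ as in Lemma~\ref{lemm:elliptic}. Let $g\colon E\to\PP^1_{k_r}$ be a function whose polar divisor is $\epsilon$ times the origin. It is separable of degree $\epsilon$, so its set $\Sigma$ of geometric branch points has at most $2\epsilon$ elements. Composing with an automorphism of $\PP^1_{k_r}$, we may assume that $\infty\notin\Sigma$.

We claim that, after replacing $g$ by $g+v$ for a suitable $v\in k_r$, the $r$ conjugates $g_i\colon E_i\to\PP^1_{k_r}$ of $g=g_0$ have pairwise disjoint branch loci. We must avoid the equalities
\[
(\beta+v)^{q^i}=\beta'+v\qquad(\beta,\beta'\in\Sigma,\quad 0<i<r).
\]
Since $r$ is prime, two solutions in $k_r$ of one of these equations differ by an element of $k$. So at most $4\epsilon^2rq$ values of $v$ are excluded. This is less than $q^r$ for large $r$, whence the claim.

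Let $B$ be the Weil restriction of $E\to\PP^1_{k_r}$ along $\PP^1_{k_r}\to\PP^1_k$. It is finite and flat over $\PP^1_k$, and
\[
B_{k_r}=E_0\times_{\PP^1}\cdots\times_{\PP^1}E_{r-1}.
\]
Over each point of $\PP^1$, all the $g_i$ but at most one are \'etale, hence $B$ is smooth. Because $\PP^1_{\kb}$ is simply connected, the geometric Galois closure of each $g_i$ is linearly disjoint from the compositum of the others. Hence $B$ is geometrically connected.

Let $\nu\colon B_{k_r}\to B$ and $f_i\colon B_{k_r}\to E_i$ be the projections, and put $\Phi=\nu_*f_0^*$. Let $D\in\Pic^0(E)$, with conjugates $D_i\in\Pic^0(E_i)$. Then $\nu^*\Phi(D)=\sum_if_i^*D_i$. For $i\neq0$ we have
\[
f_{0*}f_i^*D_i=\epsilon^{r-2}\cdot g_0^*g_{i*}D_i=0,
\]
since $\Pic^0(\PP^1)=0$. Therefore
\begin{equation}\label{eq:retract}
f_{0*}\nu^*\Phi(D)=\epsilon^{r-1}\cdot D.
\end{equation}

Now view $E$ as a $k$-scheme, and let $\alpha\in H^1(E,\mu_n)$ be a lifting of $n^{d-1}b$. By Lemma~\ref{lemm:elliptic}, the element $\alpha(b')$ generates $k^\times=k^\times/n$. Using \eqref{eq:push}, \eqref{eq:pull} and \eqref{eq:retract}, we compute
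\[
\big\langle n^{d-1}\Phi(b),\Phi(b')\big\rangle=(\nu_*f_0^*\alpha)(\Phi(b'))=\alpha\big(f_{0*}\nu^*\Phi(b')\big)=\alpha(b')^{\epsilon^{r-1}}.
\]
This element has order $n$, so $\Phi(b)$ and $\Phi(b')$ satisfy the conditions of Definition~\ref{def:adm}.
\end{proof}

\section{Zero-cycles vanishing in $K$-theory}
In this section $k$ is a finite field with $q$ elements, of characteristic $p$. Propositions~\ref{prop:tower} and \ref{prop:base} together give the following statement, which is empty for $q=2$.

\begin{theorem}\label{th:examples}
For every $d\geq2$, there is a geometrically connected variety $X$ of dimension $d$ over $k$ with the following property. Let $\ell$ be a prime dividing $q-1$, and $\ell^a$ its largest power dividing $q-1$. Then $\N(X)$ contains an element of order $\ell$ if $d>\ell$, and an element of order $\ell^a$ if $d>a\ell^a$.
\end{theorem}

A variety over a finite extension of $k$ is a variety over $k$, and the group $\N(X)$ does not depend on the base field. This allows us to reach the primes not dividing $q-1$.

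\begin{corollary}\label{cor:primes}
Let $\ell$ be a prime. There is a variety $X$ of dimension $d$ over $k$ such that $\N(X)$ has an element of order $\ell$ if and only if $\ell\neq p$ and $\ell<d$. When $\ell$ divides $q-1$, one can take $X$ geometrically connected.
\end{corollary}
\begin{proof}
The conditions are necessary by Theorem~\ref{th:bound} (by \ref{sect:top} when $d\leq1$). For the converse, apply Theorem~\ref{th:examples} to the field $k(\mu_\ell)$.
\end{proof}

\begin{corollary}
The smallest dimension of a variety $X$ over $k$ for which $\varphi\colon\CH(X)\to\gr K_0(X)$ is not an isomorphism is three if $p$ is odd, and four if $p=2$. It is attained by a geometrically connected variety when $q$ is odd or is a power of four.
\end{corollary}
\begin{proof}
By \ref{sect:top} the map $\varphi$ is bijective in codimension at most two. Thus it is bijective when $\dim X\leq2$, and its kernel is $\N(X)$ when $\dim X=3$. In the latter case $\N(X)=0$ if $p=2$, by Theorem~\ref{th:bound}. The examples are provided by Corollary~\ref{cor:primes}, with $\ell=2$ when $p$ is odd, and $\ell=3$ when $p=2$.
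\end{proof}

When the dimension is not prescribed, geometric connectedness imposes no restriction.

\begin{corollary}
A positive integer $m$ is the order of an element of $\N(X)$, for some geometrically connected variety $X$ over $k$, if and only if $m$ is prime to $p$.
\end{corollary}
\begin{proof}
The condition is necessary by Proposition~\ref{prop:frob}. Conversely, choose $j$ such that $n=q^j-1$ is a multiple of $m$ and $n\geq2$, and take $d$ large. We apply Lemma~\ref{lemm:elliptic} over $k_j$, then Proposition~\ref{prop:tower}, \eqref{item:power}, at every prime dividing $n$. We obtain a finite extension $k'/k$, a geometrically connected variety $Y$ over $k'$ with a rational point, and an element $z\in\N(Y)$ of order $m$.

Let $X$ be the Weil restriction of $Y$ to $k$. Then $X_{k'}$ is the product of the conjugates of $Y$. Let $f\colon X_{k'}\to Y$ be the projection, and $\iota\colon Y\to X_{k'}$ the section given by the conjugates of the rational point. Let $\nu\colon X_{k'}\to X$ be the natural map. Since $\varphi$ commutes with push-forwards, the class $\nu_*\iota_*z$ lies in $\N(X)$. For a non-trivial $\tau\in\operatorname{Gal}(k'/k)$, the morphism $f\circ\tau\circ\iota$ is constant, so it kills the class $z$, which has degree zero. Hence
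\[
f_*\nu^*(\nu_*\iota_*z)=\sum_\tau f_*\tau_*\iota_*z=z,
\]
and $\nu_*\iota_*z$ has order $m$.
\end{proof}

\begin{remark}
Let $\ell\neq p$, and let $\mathfrak{e}_\ell(d)$ be the largest order of an element of $\N(X)\{\ell\}$, for $X$ ranging over the varieties of dimension $d\geq2$ over $k$. Theorem~\ref{th:bound} says that $\mathfrak{e}_\ell(d)$ is at most the largest power of $\ell$ not exceeding $d-1$. By Corollary~\ref{cor:primes} this is an equality when $d\leq\ell^2$. Applying Theorem~\ref{th:examples} over $k_2$, we see that the bound of Theorem~\ref{th:bound} is attained for $d\leq4$.

Every large integer $a$ is the $\ell$-adic valuation of some $q^j-1$. For such $a$, and $d=a\ell^a+1$, Theorems~\ref{th:bound} and \ref{th:examples} give
\[
\frac{d-1}{\log_\ell d}\ \leq\ \ell^a\ \leq\ \mathfrak{e}_\ell(d)\ \leq\ d-1.
\]
We do not know the exact value of $\mathfrak{e}_\ell(d)$ in general. The first undecided case is whether $\N(X)$ can have an element of order four when $X$ is a fivefold.
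\end{remark}

\end{document}
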